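\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\title{Coloring graphs on surfaces with one extra color}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that 3-colorable graphs on any fixed surface can be 4-colored in polynomial time.
More generally, a graph $G$ excluding a fixed apex graph as a minor can be colored in polynomial time
with at most $\chi(G)+1$ colors. The best previous additive error was two, and one is optimal unless $\mathrm{P}=\mathrm{NP}$.
The main step is a strengthening of the Four Color Theorem: an $n$-vertex graph drawn in the plane with any number of crossings
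is 4-colorable provided that it is 3-colorable within distance $O(\log n)$ of the crossings.
\end{abstract}

The Four Color Theorem~\cite{AH,AHK,RSST} determines how well planar graphs can be colored in polynomial time.
Its proof gives an algorithm that uses four colors, and thus at most one color too many if the graph is not bipartite.
This cannot be improved unless $\mathrm{P}=\mathrm{NP}$, since 3-colorability of planar graphs is NP-complete~\cite{GJS}.

On other surfaces, the corresponding question has remained open. Thomassen~\cite{Tho} proved that only finitely many 6-critical graphs can be drawn
in each surface, and so 5-colorability can be tested in polynomial time. In contrast, each surface other than the sphere carries
infinitely many 5-critical graphs~\cite{Fisk,Tho}, and the complexity of 4-colorability is unknown.
Dvořák, Lidický and Mohar~\cite{DLM} studied this problem for graphs with a single crossing, and found that even there it
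leads to a conjectured strengthening of the Four Color Theorem. Consequently, the known algorithms do not distinguish between
chromatic numbers three, four and five. They approximate the chromatic number of embedded graphs with additive error $2$ and within factor $5/3$;
see the discussion in~\cite{DKadd}. We show that three can be distinguished from five.

\begin{theorem}\label{thm-surf}
For every surface $\Sigma$, there exists a polynomial-time algorithm that, given an $n$-vertex graph $G$ that can be drawn in $\Sigma$,
returns either a 4-coloring of $G$ or a non-3-colorable subgraph of $G$ of treewidth $O(\log n)$.
\end{theorem}

A graph is \emph{apex} if it can be made planar by deleting at most one vertex. Graphs of Euler genus at most $g$ exclude the apex graph $K_{3,2g+3}$ as a minor.
Demaine, Hajiaghayi and Kawarabayashi~\cite{DHK} extended the approximation with additive error $2$ to all classes excluding an apex minor.
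In such classes, even 5-colorability can be NP-complete~\cite{DT}. Nevertheless, one extra color suffices in this generality as well.

\begin{theorem}\label{thm-apex}
For every apex graph $H$, there exists a polynomial-time algorithm that colors any $H$-minor-free graph $G$ with at most $\chi(G)+1$ colors.
In particular, such an algorithm exists for graphs on any fixed surface.
\end{theorem}

Since bipartite graphs can be colored optimally, we also get approximation within factor $4/3$.
If $H$ is non-planar, then both bounds are best possible unless $\mathrm{P}=\mathrm{NP}$.
Some restriction on $H$ is necessary, as Dvořák and Kawarabayashi~\cite{DKadd} proved that no fixed additive error
can be achieved for all proper minor-closed classes unless $\mathrm{P}=\mathrm{NP}$.

Both algorithms rest on a precoloring extension theorem for four colors. For a set $X$ of vertices of a graph $G$,
let $N_G^r[X]$ denote the set of vertices at distance at most $r$ from $X$. All graphs are simple, all colorings are proper,
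a $k$-coloring uses colors from $[k]=\{1,\ldots,k\}$, and logarithms are binary unless a base is shown.

\begin{theorem}\label{thm-ext}
Let $G$ be a planar graph with at most $n$ vertices, let $X\subseteq V(G)$, and let $r\ge 10\log n+13$ be an integer.
If $\psi$ is a 3-coloring of $G[N_G^r[X]]$, then $G$ has a 4-coloring that agrees with $\psi$ on $X$.
Given $\psi$, such a coloring can be found in polynomial time.
\end{theorem}

Nothing is assumed about the size or the position of $X$, or about the rest of $G$.
The case $X=\emptyset$ is the Four Color Theorem, which we use in the proof; no further computer assistance is needed.
Theorem~\ref{thm-ext} applies to non-planar graphs as follows.

\begin{corollary}\label{cor-nonplanar}
Let $G$ be a graph with at most $n$ vertices, let $X\subseteq V(G)$ be such that $G-X$ is planar, and let $r\ge 10\log n+14$ be an integer.
Given a 3-coloring $\psi$ of $G[N_G^r[X]]$, we can find in polynomial time a 4-coloring of $G$ that agrees with $\psi$ on $X$.
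\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm-ext} to the graph $G-X$, the set $N_G^1[X]\setminus X$ and the radius $r-1$, and color $X$ according to $\psi$.
\end{proof}

For a graph drawn in the plane with crossings, we can let $X$ consist of the ends of the crossed edges, which gives the statement in the abstract.

The closest earlier results concern Eulerian triangulations. Hutchinson, Richter and Seymour~\cite{HRS} proved that
those of large edge-width on an orientable surface are 4-colorable, and Dvořák, Moore, Seifrtová and Šámal~\cite{DMSS} studied
precoloring extension in plane near-Eulerian triangulations. Kawarabayashi and Ozeki~\cite{KO} gave a simple algorithm for 4-coloring
3-colorable planar graphs. In these results, the hypothesis concerns the whole graph.
For us it is essential that $\psi$ is only needed near $X$, because we can arrange this part to have logarithmic treewidth, and thus we can find $\psi$.
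Logarithmic treewidth was used in a similar way for five or more colors in~\cite{DKlist,DT}.

As explained in~\cite{DLM}, precolored vertices interfere with Kempe chain arguments. Our reductions use no Kempe chains.
They take place in the 3-colored zone around $X$, and they gradually pinch this zone until $X$ is separated from the uncolored part of the graph by cut vertices.

In Section~\ref{sec-red}, we derive Theorem~\ref{thm-surf} from Theorem~\ref{thm-ext}, which is proved in Section~\ref{sec-ext}.
Section~\ref{sec-apex} contains the proof of Theorem~\ref{thm-apex}. We do not determine the complexity of 4-colorability on surfaces,
nor do we settle the conjecture of~\cite{DLM}; Section~\ref{sec-open} discusses the limits of the method.

\section{Reduction to a planar extension problem}\label{sec-red}

To use Corollary~\ref{cor-nonplanar}, we need a planarizing set whose neighborhoods have small treewidth.
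Let $\Gamma_k$ be the graph obtained from the $k\times k$ grid by adding parallel diagonals to all its squares, and then joining a corner of degree two
to all vertices on the boundary of the grid.

\begin{theorem}[Fomin, Golovach and Thilikos~\cite{FGT}]\label{thm-fgt}
For every apex graph $H$, there exists a constant $c_H$ such that every connected $H$-minor-free graph of treewidth at least $c_Hk$
can be turned into $\Gamma_k$ by contracting edges.
\end{theorem}

\begin{lemma}\label{lemma-planarize}
For every $g\ge 0$, there exist a constant $c$ and a polynomial-time algorithm that, given a graph $G$ of Euler genus at most $g$ and a vertex $z$,
finds a set $X\subseteq V(G)$ containing $z$ such that $G-X$ is planar and $G[N_G^r[X]]$ has treewidth at most $cr$ for every integer $r\ge 1$.
\end{lemma}
\begin{proof}
We can treat the components separately, so assume that $G$ is connected. Consider a breadth-first search tree rooted at $z$.
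By the tree-cotree decomposition~\cite{Epp}, there are at most $2g$ paths in this tree starting at $z$ such that deleting their vertices
leaves a planar graph. We find them by trying all possibilities, and add the one-vertex path $z$.
Let $X$ be the vertex set of these $m\le 2g+1$ paths. The graph $G'=G[N_G^r[X]]$ is connected.

For $i\ge 0$, let $B_i$ consist of the vertices of $G'$ whose distance from $z$ in $G$ is $i$ or $i+1$. These sets form a path decomposition of $G'$.
Each $v\in B_i$ is at distance at most $r$ in $G'$ from a vertex $x$ of one of the chosen paths $P$, and the distance from $z$ to $x$ is between $i-r$ and $i+r+1$.
Hence $v$ is at distance at most $2r+1$ in $G'$ from the vertex of $P$ whose distance from $z$ is $\min(i,|E(P)|)$.
Thus every bag is a union of $m$ sets, each consisting of vertices at pairwise distance at most $D=4r+2$ in $G'$.

Suppose that $G'$ can be contracted to $\Gamma_k$, where $k>2D+2$. Contractions do not increase distances, and so the images of the bags form a path decomposition of $\Gamma_k$
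with the same property. Let $Q$ be the subgrid obtained by deleting the first and last $D+1$ rows and columns.
A path of length at most $D$ starting in $Q$ does not reach the boundary of the grid, and thus each of its edges changes each coordinate by at most one.
It follows that each bag meets at most $m(D+1)$ rows and at most $m(D+1)$ columns of $Q$.

The unions of a row and a column of $Q$ are connected and pairwise intersect. By the Helly property of intervals, some bag meets all of them, and this bag meets
all rows or all columns of $Q$. Therefore $k\le (m+2)(D+1)$. The lemma follows from Theorem~\ref{thm-fgt} with $H=K_{3,2g+3}$.
\end{proof}

If an $n$-vertex graph has treewidth $O(\log n)$, then a tree decomposition of width $O(\log n)$ can be found in polynomial time~\cite{BDDFLP}.
Each clique is contained in a bag. Hence, for fixed $k$, the usual dynamic programming finds in polynomial time a function from the vertices to $[k]$
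satisfying given constraints on cliques of bounded size, or shows that there is none.

\begin{proof}[Proof of Theorem~\ref{thm-surf}]
Let $X$ be the set from Lemma~\ref{lemma-planarize} and let $r=\lceil 10\log n\rceil+14$.
The graph $G[N_G^r[X]]$ has treewidth $O(\log n)$, so we can either find a 3-coloring of it or determine that it has none.
In the former case we apply Corollary~\ref{cor-nonplanar}, and in the latter case we return this subgraph.
\end{proof}

\section{Extending 3-colorings}\label{sec-ext}

To prove Theorem~\ref{thm-ext}, we delete one color class of $\psi$ and let the faces of the remaining graph play the role of its vertices.
For a plane graph $F$, let $F^+$ be the graph obtained from $F$ by adding each face as a new vertex, adjacent to all vertices on its boundary.
The graph $F^+$ is planar.

Fix integers $t\ge 1$ and $r\ge 4t+9$. A \emph{leveling} of $F$ is a function $\ell:V(F)\to\{0,\ldots,r\}$ such that every edge $uv$ satisfies
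\[|\ell(u)-\ell(v)|=1\quad\text{or}\quad \ell(u)=\ell(v)=r.\]
A vertex $v$ is \emph{low} if $\ell(v)\le 7$, and \emph{middle} if $8\le \ell(v)\le 4t+8$.
The middle vertices induce a bipartite subgraph, with parts given by the parity of the level.
Define $\tau:V(F^+)\to[3]$ to be $1$ on the vertices of odd level, $2$ on the vertices of even level, and $3$ on the faces.
Let $L(F)$ be the subgraph of $F^+$ induced by the low vertices and all the faces.
A 4-coloring $\varphi$ of $F^+$ is \emph{tidy} if for every component $K$ of $L(F)$, there is a permutation $\pi_K$ of $[4]$
such that $\varphi=\pi_K\circ\tau$ on $K$. This places no restriction on a face that is not incident with any low vertex.

We are going to find a tidy coloring using two reductions. The first one folds a 4-face; in $F^+$, it is the reduction of a vertex of degree four
used in~\cite{DLM}. The second one deletes a sparse set of vertices of $F$, and thus merges the faces around it.
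It can be viewed as a generalization of Franklin's reduction~\cite{Fra} of a vertex of degree six whose neighbors all have degree six.
It relies on the following standard consequence of the kernel method. For $S\subseteq V(F)$, let $e(S)$ be the number of edges of $F$ with at least one end in $S$.

\begin{lemma}\label{lemma-sparse}
Let $W$ be a non-empty set of vertices of a graph $F$ such that $F[W]$ is bipartite and $e(W)\le 2|W|$.
There exists a non-empty set $S\subseteq W$ such that $F[S]$ can be colored from any lists
in which each $v\in S$ has at least $3-a(v)$ colors, where $a(v)$ is the number of neighbors of $v$ in $V(F)\setminus S$.
The set and the coloring can be found in polynomial time.
\end{lemma}
\begin{proof}
We start with $S=W$ and maintain that $S\neq\emptyset$ and $e(S)\le 2|S|$. Using a matching algorithm, we try to assign each edge incident with $S$ to one of its ends in $S$
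so that no vertex receives more than two edges. If this fails, then by Hall's theorem we obtain a set $A$ of edges incident with $S$ such that the set $T$
of their ends in $S$ satisfies $|A|>2|T|$. Then $\emptyset\neq T\neq S$ and $e(S\setminus T)\le e(S)-|A|<2|S\setminus T|$.
We replace $S$ by $S\setminus T$ and try again.

Once the assignment exists, direct each edge of $F[S]$ away from the end to which it is assigned.
All $a(v)$ edges from $v\in S$ to $V(F)\setminus S$ are assigned to $v$, and so the outdegree of $v$ in $F[S]$ is at most $2-a(v)$.
An oriented bipartite graph can be colored from any lists whose sizes exceed the outdegrees~\cite{AT}.
The proof of this fact by Bondy, Boppana and Siegel (see~\cite{AT}) repeatedly removes a kernel, and gives a polynomial-time algorithm.
\end{proof}

The next lemma is the core of the paper. Its last step is an exponential growth argument of the kind used for hyperbolic families of graphs~\cite{PT}.

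\begin{lemma}\label{lemma-tidy}
If $F$ is a plane graph with a leveling $\ell$ and $|V(F)|\le (4/3)^t$, then $F^+$ has a tidy 4-coloring. It can be found in polynomial time.
\end{lemma}
\begin{proof}
We use induction on $|V(F)|$. If no vertex has level $r$, then $\tau$ itself is a tidy coloring.
If no vertex is low, then every 4-coloring of $F^+$ is tidy, and one exists by the Four Color Theorem.
Hence, assume that $F$ has both a low vertex and a vertex of level $r$.

Suppose first that $F$ is disconnected. Then some face $f$ contains a simple closed curve that separates $F$ into non-empty graphs $F_1$ and $F_2$.
Let $f_i$ be the face of $F_i$ containing $f$. The graph $F^+$ is obtained from the disjoint union of $F_1^+$ and $F_2^+$ by identifying $f_1$ with $f_2$,
and $L(F)$ is obtained from $L(F_1)$ and $L(F_2)$ in the same way. For $i\in\{1,2\}$, take a tidy coloring of $F_i^+$ and permute its colors
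so that it equals $\tau$ on the component of $L(F_i)$ containing $f_i$. The union of these colorings is a tidy coloring of $F^+$.
Thus, we can assume that $F$ is connected. In particular, every level from $7$ to $r$ occurs in $F$.

Suppose next that a face $f$ is bounded by a 4-cycle $v_1v_2v_3v_4$ of middle vertices.
If $\ell(v_1)\neq\ell(v_3)$, then these two levels differ by two, and both $\ell(v_2)$ and $\ell(v_4)$ equal their average.
By symmetry, we can therefore assume that $\ell(v_1)=\ell(v_3)$. This implies that $v_1$ and $v_3$ are not adjacent.
Let $F'$ be obtained by drawing the edge $v_1v_3$ in $f$, contracting it, and keeping one edge from each class of parallel edges.
Then $\ell$ gives a leveling of $F'$, and $(F')^+$ has a tidy coloring $\varphi'$.

Map each vertex of $F$ to the corresponding vertex of $F'$, and each face other than $f$ to the face of $F'$ of which it becomes a part.
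This is a homomorphism $h$ from $F^+-f$ to $(F')^+$. It preserves $\tau$ and maps $L(F)-f$ into $L(F')$.
The coloring $\varphi'\circ h$ uses at most three colors on the four neighbors of $f$, and so it extends to $f$.
Since $f$ is an isolated vertex of $L(F)$, the resulting coloring is tidy. Thus, we can assume that
\begin{itemize}
\item[(1)] no face of $F$ is bounded by a 4-cycle of middle vertices.
\end{itemize}

Suppose now that a non-empty set $W$ of middle vertices satisfies $e(W)\le 2|W|$. Let $S\subseteq W$ and $a(v)$ be as in Lemma~\ref{lemma-sparse},
let $F'=F-S$, and let $\varphi'$ be a tidy coloring of $(F')^+$. Map each vertex of $F'$ to itself and each face of $F$ to the face of $F'$ containing it.
This is a homomorphism $h$ from $F^+-S$ to $(F')^+$, which preserves $\tau$ and maps $L(F)$ into $L(F')$.
Hence, any extension of $\varphi'\circ h$ to a 4-coloring of $F^+$ is tidy.

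For $v\in S$, all faces of $F$ incident with $v$ lie in the face of $F'$ that contains the point $v$, and so they all have the same color.
Consequently, at most $1+a(v)$ colors appear on the neighbors of $v$ in $F^+-S$, and at least $3-a(v)$ colors are available for $v$.
By Lemma~\ref{lemma-sparse}, the coloring extends to $S$. Thus, we can assume that
\begin{itemize}
\item[(2)] every non-empty set $W$ of middle vertices satisfies $e(W)>2|W|$.
\end{itemize}

We show that this is impossible. For $0\le j\le 2t$, let
\[W_j=\{v\in V(F): |\ell(v)-(2t+8)|\le j\}.\]
These sets are non-empty and consist of middle vertices. Fix $j\le 2t-2$, let $Q=F[W_{j+1}]$, and let us count the faces of $Q$.
\begin{itemize}
\item Consider a face of $Q$ that is also a face of $F$. Since $F$ is connected, it is bounded by a single closed walk, whose length is even because $Q$ is bipartite.
In a connected plane graph with at least four vertices, every facial walk of length at most four is a cycle. By (1), the walk therefore has length at least six.
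Hence, there are at most $|E(Q)|/3$ such faces.
\item Consider any other face $f$ of $Q$. Since $Q$ is an induced subgraph, $f$ contains a vertex of $F$.
Follow a path in $F$ from this vertex until it first reaches $W_{j+1}$. The preceding vertex of the path lies in $f$ and belongs to $W_{j+2}\setminus W_{j+1}$.
Hence, there are at most $|W_{j+2}|-|W_{j+1}|$ such faces.
\end{itemize}
By Euler's formula, the number of edges of $Q$ is at most the number of its vertices and faces together. Thus
$|E(Q)|\le |W_{j+2}|+|E(Q)|/3$. Every edge incident with $W_j$ belongs to $Q$, and so (2) gives
\[2|W_j|<e(W_j)\le |E(Q)|\le \tfrac32|W_{j+2}|.\]
It follows that $|W_{2t}|>(4/3)^t|W_0|\ge |V(F)|$, which is a contradiction.

The proof gives an algorithm. In the base case, we use the quadratic-time 4-coloring algorithm of~\cite{RSST}.
The last paragraph shows that it suffices to look for the set $W$ among $W_0,\ldots,W_{2t-2}$.
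Each step either splits the vertex set in two or makes it smaller, and so the number of recursive calls is linear.
\end{proof}

A tidy coloring matches $\psi$ near $X$ only up to permutations, which can differ from place to place.
We correct them by changing one color at a time in successive distance layers, a device familiar from~\cite{AM,HRS}.

\begin{proof}[Proof of Theorem~\ref{thm-ext}]
Let $t=\lfloor\log_{4/3}n\rfloor+1$. Then $n\le(4/3)^t$ and $t\le \frac52\log n+1$, and so $r\ge 4t+9$.
Draw $G$ in the plane, let $I=\psi^{-1}(3)$, and let $F=G-I$. Let $d(v)$ denote the distance from $v$ to $X$ in $G$.

For $v\in V(F)$ with $d(v)\le r$, let $d'(v)$ be the element of $\{d(v),d(v)+1\}$ with the same parity as $\psi(v)$, and let $\ell(v)=\min(d'(v),r)$.
For all other vertices of $F$, let $\ell(v)=r$. Consider an edge $uv$ of $F$ with $\ell(u)<r$.
Both its ends are colored by $\psi$, one by $1$ and the other by $2$. Thus $|d'(u)-d'(v)|$ is odd and at most two, that is, it equals one.
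Since $d'(u)<r$, we have $\ell(u)=d'(u)$ and $\ell(v)=d'(v)$. Therefore, $\ell$ is a leveling.

Let $h$ map each vertex of $F$ to itself and each vertex of $I$ to the face of $F$ in which it is drawn.
Since $I$ is independent, $h$ is a homomorphism from $G$ to $F^+$. Composing it with a tidy coloring from Lemma~\ref{lemma-tidy},
we obtain a 4-coloring $\varphi$ of $G$. If $d(v)\le 6$, then $h(v)$ belongs to $L(F)$ and $\tau(h(v))=\psi(v)$.
Hence, for each component $K$ of $G[N_G^6[X]]$, there is an injection $\pi^K_6:[3]\to[4]$ such that $\varphi=\pi^K_6\circ\psi$ on $K$.

Any injection $[3]\to[4]$ can be turned into the identity in at most six steps, each of which changes one value and preserves injectivity.
Indeed, for $i=1,2,3$ in turn, if an element other than $i$ is mapped to $i$, then we first map it to the unused color; and then we map $i$ to $i$.
Thus, we can choose injections $\pi^K_0,\ldots,\pi^K_5$ such that $\pi^K_0$ is the identity and for $0\le i\le 5$, the injections $\pi^K_i$ and $\pi^K_{i+1}$ differ in at most one value.
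For each $K$, recolor each $v\in V(K)$ by $\pi^K_{d(v)}(\psi(v))$.

The result agrees with $\psi$ on $X$, and with $\varphi$ on the vertices with $d(v)\ge 6$.
It remains to check the edges $uv$ of a component $K$. We have $\psi(u)\neq\psi(v)$, and so the injections $\pi^K_{d(u)}$ and $\pi^K_{d(v)}$
agree on at least one of these two colors. Hence, the new colors of $u$ and $v$ are the images of $\psi(u)$ and $\psi(v)$ under a single injection, and they are distinct.
\end{proof}

\section{Coloring apex-minor-free graphs}\label{sec-apex}

For five or more colors, the analogue of Theorem~\ref{thm-ext} follows from the work of Postle and Thomas~\cite{PT}.
We give the derivation in the Appendix (Lemma~\ref{lemma-five}). Applying it as in the proof of Corollary~\ref{cor-nonplanar}, we obtain a statement
that covers all numbers of colors.

\begin{corollary}\label{cor-allk}
There exists a constant $C$ such that the following holds for all $k\ge 3$ and $n\ge 2$.
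Let $G$ be a graph with at most $n$ vertices, let $G-X$ be planar, and let $r\ge C\log n$ be an integer.
If $\psi$ is a $k$-coloring of $G[N_G^r[X]]$, then $G$ has a $(k+1)$-coloring that agrees with $\psi$ on $X$.
For fixed $k$, it can be found in polynomial time.
\end{corollary}

We also need the structure theorem for apex-minor-free graphs. A graph $J$ is \emph{$a$-nearly embedded} if there are a set $A$ of at most $a$ vertices
and subgraphs $J_0,\ldots,J_m$, where $m\le a$ and $J-A=J_0\cup\cdots\cup J_m$, with the following properties.
\begin{itemize}
\item The \emph{embedded part} $J_0$ is drawn in a surface of Euler genus at most $a$, which contains pairwise disjoint closed disks $\Delta_1,\ldots,\Delta_m$.
\item The \emph{vortices} $J_1,\ldots,J_m$ are pairwise vertex-disjoint. The disk $\Delta_i$ meets the drawing of $J_0$ exactly in the
vertices $v_1,\ldots,v_s$ of $V(J_0)\cap V(J_i)$, which lie on its boundary in this order. Moreover, $J_i$ has a path decomposition with bags
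$B_1,\ldots,B_s$ of size at most $a$ such that $v_j\in B_j$ for each $j$.
\item All neighbors of the vertices of $A$ belong to $A$ or to the vortices.
\end{itemize}
The vertices of $A$ and of the vortices are \emph{exceptional}. Note that every edge with a non-exceptional end belongs to $J_0$.

\begin{theorem}[Dvořák and Thomas~\cite{DT}]\label{thm-struct}
For every apex graph $H$, there exists an integer $a$ as follows. Given an $H$-minor-free graph $G$, we can find in polynomial time
a tree decomposition $(T,\beta)$ of $G$ and, for each $t\in V(T)$, an $a$-nearly embedded graph $J^t\supseteq G[\beta(t)]$ with vertex set $\beta(t)$, such that
\begin{itemize}
\item for each neighbor $u$ of $t$, the set $\beta(t)\cap\beta(u)$ is a clique of size at most $a$ in $J^t$, and
\item every triangle in the embedded part of $J^t$ bounds a 2-cell face.
\end{itemize}
\end{theorem}

In~\cite{DT}, this is stated in terms of clique-sums and for arbitrary $H$; for an apex graph $H$, there are no major apex vertices in the sense of that paper.
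The last condition implies that an embedded part containing $K_4$ is equal to $K_4$, since the four triangular faces cover the surface.

Lemma~\ref{lemma-planarize} extends to nearly embedded graphs by the usual treatment of vortices.

\begin{lemma}\label{lemma-planarize2}
For every $a$, there exist a constant $c$ and a polynomial-time algorithm as follows. Given an $a$-nearly embedded graph $J$ and a set $Z$ consisting of all exceptional vertices
and at most $a+4$ other vertices, the algorithm finds a set $X\supseteq N_J^1[Z]$ such that $J-X$ is planar and $J[N_J^r[X]]$ has treewidth at most $cr$ for every integer $r\ge 1$.
\end{lemma}
\begin{proof}
Let $M$ be obtained from $J_0$ by adding the missing edges of the path $v_1\ldots v_s$ for each vortex, and a new vertex $z$ adjacent to all of $Z\cap V(J_0)$.
The Euler genus of $M$ is bounded in terms of $a$. Indeed, we can draw the path and a copy of $z$ in each disk $\Delta_i$,
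and then use at most $2a+4$ handles to identify the copies and to draw the other edges at $z$.
Let $Y$ be the set given by Lemma~\ref{lemma-planarize} for $M$ and $z$. Let $X_0=(Y\setminus\{z\})\cup Z$ and $X=N_J^1[X_0]$.
The graph $J-X$ is a subgraph of $M-Y$, and so it is planar.

A shortest path in $J$ from a vertex of $J_0$ to $X_0$ is contained in $J_0$, since only its last vertex can be exceptional.
This last vertex is in $N_M^1[Y]$. Hence $N_J^r[X]\cap V(J_0)\subseteq N_M^{r+2}[Y]$.
Take a tree decomposition of $M[N_M^{r+2}[Y]]$ of width $O(r)$. For each vortex and each $j$, add $B_j$ to all bags that originally contained $v_j$, and add $A$ to all bags.
The vertices $v_j$ for which $B_j$ contains a given vertex form a path in $M[N_M^{r+2}[Y]]$.
Therefore, we obtain a tree decomposition of a supergraph of $J[N_J^r[X]]$, and its width is $O(r)$.
\end{proof}

It remains to combine the pieces. The difficulty is that $J^t$ contains edges that are not in $G$, and so it need not be $k$-colorable when $G$ is.
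We contract those whose ends are known to need the same color, and we use the extra color to deal with the others.

\begin{lemma}\label{lemma-gap}
For every apex graph $H$ and integer $k\ge 3$, there exists a polynomial-time algorithm that, given an $H$-minor-free graph $G$,
either finds a $(k+1)$-coloring of $G$ or correctly reports that $G$ is not $k$-colorable.
\end{lemma}
\begin{proof}
Let $n=|V(G)|\ge 2$ and $r=\lceil C\log n\rceil$, with $C$ from Corollary~\ref{cor-allk}. Apply Theorem~\ref{thm-struct} and choose a root of $T$.
For $t\in V(T)$, let $\sigma(t)$ be the intersection of $\beta(t)$ with the bag of the parent of $t$, or the empty set if $t$ is the root.
Let $G_t$ be the subgraph of $G$ induced by the union of the bags of $t$ and its descendants.

A \emph{relaxation} of a function $\theta:\sigma(t)\to[k]$ is obtained by choosing a possibly empty set on which $\theta$ is constant, and changing the values on this set to $k+1$.
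Proceeding from the leaves, we compute a set $\Theta_t$ of functions $\sigma(t)\to[k]$ such that
\begin{itemize}
\item[(a)] the restriction of every $k$-coloring of $G_t$ to $\sigma(t)$ belongs to $\Theta_t$, and
\item[(b)] every relaxation of every element of $\Theta_t$ extends to a $(k+1)$-coloring of $G_t$.
\end{itemize}
We also store one extension for each of the boundedly many relaxations. At the root, (a) and (b) give the required output.
Suppose that all children of $t$ have been processed.

Let $Z$ consist of $\sigma(t)$ and the exceptional vertices of $J^t$. If the embedded part of $J^t$ is $K_4$, we add its vertices to $Z$ as well.
A child $u$ of $t$ is \emph{small} if $\sigma(u)\cap Z=\emptyset$. In that case, $\sigma(u)$ is a clique in the embedded part and $|\sigma(u)|\le 3$.

We first construct an equivalence $\approx$ on $\beta(t)$, starting with equality. A function $\theta\in\Theta_u$ is \emph{compatible} if it
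has the same value on any two equivalent vertices of $\sigma(u)$. As long as there are a small child $u$ and non-equivalent vertices $x,y\in\sigma(u)$
such that all compatible $\theta\in\Theta_u$ satisfy $\theta(x)=\theta(y)$, we merge the classes of $x$ and $y$.
By (a) and induction on the number of merges, every $k$-coloring of $G_t$ is constant on each class.
Hence, if in the end an edge of $G$ has equivalent ends, or some small child has no compatible function, then we can let $\Theta_t=\emptyset$.
Assume that this is not the case. We claim the following.
\begin{itemize}
\item[($\star$)] Let $u$ be a small child. If a function $\sigma(u)\to[k+1]$ gives two vertices the same value exactly when they are equivalent,
then it extends to a $(k+1)$-coloring of $G_u$.
\end{itemize}
Since we can permute the colors, it suffices to find one such function that extends.
If $\sigma(u)$ meets at most one class, then any compatible function will do. Otherwise, since the merging has stopped, some compatible $\theta\in\Theta_u$ is not constant.
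Either $\theta$ distinguishes all the classes, or $\sigma(u)$ meets three classes and exactly two of them have the same value.
In the latter case, we change the value on one of these two classes to $k+1$. In both cases, ($\star$) follows from (b).

Each class of $\approx$ with more than one element induces a connected subgraph of $J^t-Z$. Let $J$ be obtained from $J^t$ by contracting each class to a vertex.
Then $J$ is $a$-nearly embedded, with the same exceptional vertices. Let $\sigma'(u)$ be the clique of $J$ corresponding to $\sigma(u)$.
We view a function on vertices of $J$ also as a function on the corresponding vertices of $\beta(t)$.
An edge of $J$ is \emph{real} if it arises from an edge of $G$.

Let $X$ be the set given by Lemma~\ref{lemma-planarize2} for $J$ and $Z$, and let $U=N_J^{r+1}[X]$. A function $\psi:U\to[k]$ is \emph{admissible} if
\begin{itemize}
\item the ends of each real edge of $J[U]$ have distinct values, and
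\item for each child $u$ with $\sigma'(u)\subseteq U$, the restriction of $\psi$ to $\sigma(u)$ belongs to $\Theta_u$.
\end{itemize}
Let $\Theta_t$ be the set of restrictions of admissible functions to $\sigma(t)$.
All the constraints concern cliques of $J[U]$, and this graph has treewidth $O(\log n)$. Thus, in polynomial time we can compute $\Theta_t$ together with
an admissible function for each of its elements. Every $k$-coloring of $G_t$ is constant on the classes of $\approx$ and gives an admissible function, and so (a) holds.

To prove (b), let $\psi$ be admissible and let $Y\subseteq\sigma(t)$ be a set on which $\psi$ is constant.
Let $J'$ be obtained from $J$ by deleting all edges $xy$ such that $x,y\in N_J^r[X]$ and $\psi(x)=\psi(y)$. No real edge is deleted.
Since $N_{J'}^r[X]\subseteq N_J^r[X]$, Corollary~\ref{cor-allk} gives a $(k+1)$-coloring of $J'$ that agrees with $\psi$ on $X$.
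Let $\varphi$ be obtained from it by recoloring $Y$ with $k+1$. The set $Y$ is independent in $J'$ and all its neighbors are in $X$, and so $\varphi$ is still a coloring of $J'$.
In particular, $\varphi$ gives a coloring of $G[\beta(t)]$. It remains to show that for each child $u$, the restriction of $\varphi$ to $\sigma(u)$ extends to $G_u$.
\begin{itemize}
\item If $u$ is not small, then $\sigma'(u)\subseteq N_J^1[Z]\subseteq X$. Hence, on $\sigma(u)$, the function $\varphi$ is a relaxation of $\psi$, and (b) for $u$ applies.
\item If $u$ is small and $\varphi$ is injective on $\sigma'(u)$, then ($\star$) applies.
\item Otherwise, $u$ is small and $\varphi$ uses at most two colors on $\sigma'(u)$. Some edge of this clique was deleted, which implies $\sigma'(u)\subseteq U$.
Thus the restriction of $\psi$ to $\sigma(u)$ belongs to $\Theta_u$. Any two vertices of $\sigma'(u)$ with the same color in $\varphi$ are joined by a deleted edge,
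and so they have the same value in $\psi$. Consequently, either $\varphi$ and $\psi$ partition $\sigma'(u)$ in the same way, or $\psi$ is constant on it and $\varphi$ splits it into two parts.
In both cases, the restriction of $\varphi$ is a relaxation of the restriction of $\psi$ up to a permutation of colors, and (b) for $u$ applies.
\end{itemize}
Each of these extensions is obtained from a stored coloring by permuting the colors. Together with $\varphi$, they form the required coloring of $G_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-apex}]
If $G$ is bipartite, we color it optimally. Otherwise, we run the algorithm of Lemma~\ref{lemma-gap} for $k=3,4,\ldots$ until it returns a coloring.
This happens for some $k\le\chi(G)$, and $\chi(G)$ is bounded by a constant depending only on $H$.
\end{proof}

\section{What about testing 4-colorability?}\label{sec-open}

If Theorem~\ref{thm-ext} held for every 4-coloring $\psi$ of the neighborhood of $X$, then the argument of Section~\ref{sec-red} would decide 4-colorability on every surface.
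However, this is false even for a radius linear in $n$. Let $n\equiv 1\pmod 4$, and consider the planar graph with vertices $v_1,\ldots,v_n$ in which
$v_i$ and $v_j$ are adjacent when $1\le|i-j|\le 3$. Every 4-coloring gives $v_1$ and $v_n$ the same color. Yet if $r\le n/6-1$, then
every precoloring of $\{v_1,v_n\}$ extends to a 4-coloring of the vertices at distance at most $r$ from this set.
This example has bounded treewidth, but the non-4-colorable triangulations of Fisk~\cite{Fisk} show that long-range constraints also occur without small separators.
An exact algorithm would have to recognize such constraints. Theorem~\ref{thm-ext} shows that they never obstruct a precoloring which extends to a sufficiently wide 3-colored zone.

We do not know how wide the zone has to be. The logarithmic radius is needed only for the growth argument in Lemma~\ref{lemma-tidy}.

\begin{question}
Does Theorem~\ref{thm-ext} hold with $r$ equal to an absolute constant?
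\end{question}

A positive answer would imply that every non-4-colorable graph on a fixed surface has a non-3-colorable subgraph of bounded treewidth.

\section*{Appendix}

Here we supply the case $k\ge 4$ of Corollary~\ref{cor-allk}. It is a routine consequence of two known results, and it is not needed for Theorems~\ref{thm-surf} and~\ref{thm-ext}.
The first result is the planar case of the linear bound on the size of critical graphs with precolored vertices.

\begin{theorem}[Postle and Thomas~\cite{PT}]\label{thm-pt}
There exists a constant $\gamma\ge 1$ as follows. For every $q\ge 5$, planar graph $P$ and set $S\subseteq V(P)$, there is a subgraph $P'$ of $P$
with $S\subseteq V(P')$ and $|V(P')|\le\gamma|S|$ such that every function $S\to[q]$ that extends to a $q$-coloring of $P'$ also extends to a $q$-coloring of $P$.
\end{theorem}

\begin{theorem}[Frederickson~\cite{Fre}]\label{thm-fre}
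For every $\varepsilon>0$, there exists $p$ as follows. Any planar graph with $m$ vertices can in polynomial time be expressed as a union of subgraphs $P_1,\ldots,P_s$,
each with at most $p$ vertices, such that $\sum_i|\partial P_i|\le\varepsilon m$. Here $\partial P_i$ is the set of vertices that $P_i$ shares with the other subgraphs.
\end{theorem}

\begin{lemma}\label{lemma-five}
Let $q\ge 5$ be fixed, let $G$ be a planar graph with at most $n$ vertices, let $X\subseteq V(G)$, and let $r\ge 3\gamma\log n$ be an integer.
Given a $q$-coloring $\psi$ of $G[N_G^r[X]]$, we can find in polynomial time a $q$-coloring of $G$ that agrees with $\psi$ on $X$.
\end{lemma}
\begin{proof}
Let $\varepsilon=1/(3\gamma)$. We find such a coloring for every induced subgraph $G'$ of $G$ containing $X$, by induction on $|V(G')|$.
Let $V_j$ be the set of vertices of $G'$ whose distance from $X$ in $G$ is at least $j$. If $V_{r+1}=\emptyset$, we use $\psi$.
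Otherwise, since $(1-\varepsilon)^{r+1}n<1$, there is $j\in\{0,\ldots,r\}$ such that the set $R=V_j\setminus V_{j+1}$ has size at most $\varepsilon|V_j|$.

Apply Theorem~\ref{thm-fre} to $G[V_j]$, and let $S_i=\partial P_i\cup(R\cap V(P_i))$.
We have $\sum_i|S_i|\le 2\varepsilon|V_j|$, and so $|V(P_i)|>\gamma|S_i|$ for some $i$.
By Theorem~\ref{thm-pt}, there is a vertex $v\in V(P_i)\setminus S_i$ such that every function $S_i\to[q]$ that extends to a $q$-coloring of $P_i-v$
also extends to a $q$-coloring of $P_i$. Since $P_i$ has bounded size, we can find $v$ by exhaustive search.

Color $G'-v$ by induction, and then recolor $V(P_i)\setminus S_i$ so as to obtain a coloring of $P_i$.
The set $V(P_i)\setminus S_i$ is contained in $V_{j+1}$. Hence it is disjoint from $X$, and all edges of $G'$ incident with it belong to $P_i$.
Thus we obtain the required coloring of $G'$.
\end{proof}

\end{document}
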